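\documentclass[10pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\FF}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\QQ}{\mathcal{Q}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\Cs}{C_{\#}}
\newcommand{\sd}{\mathbin{\triangle}}
\DeclareMathOperator{\Cor}{Cor}
\DeclareMathOperator{\lev}{lev}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title[Hyperbolic maps without complexity bounds]{Conservative piecewise affine hyperbolic maps mix rapidly, but not always exponentially}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that every invertible, volume-preserving, piecewise affine, uniformly hyperbolic map, in any dimension, has finitely many ergodic components, and that its correlations decay faster than any power, up to a period. Nothing is assumed about the complexity of the singularities, their position, or the regularity of the invariant distributions. Exponential mixing can nevertheless fail. We construct a symplectic example in dimension four with correlations as large as $e^{-C\sqrt n}$, for which no Banach space gives a spectral gap. Variants show that piecewise analytic symplectic hyperbolic maps can mix as slowly as $n^{-1-\epsilon}$, and that arbitrarily weak dissipation can create infinitely many attractors.
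\end{abstract}
\maketitle

The statistical behavior of a hyperbolic map with singularities results from a competition: the dynamics stretches unstable manifolds, and the singularities cut them. One expects stretching to win, and to produce finitely many physical measures which mix exponentially up to a period. In practice, this outcome is secured by a hypothesis. The \emph{complexity}, that is, the largest number of smoothness domains of $T^n$ meeting at one point, is required to grow more slowly than the expansion. This paper is about what happens without that hypothesis.

For piecewise expanding maps, its role has long been studied. It cannot be dropped in finite differentiability \cite{Ts00,Bu01}. It is superfluous for piecewise analytic maps of the plane \cite{Bu00,Ts00'} and, by a theorem of Tsujii \cite{Ts01}, for piecewise affine maps in all dimensions.

For piecewise hyperbolic maps, Pesin \cite{Pe} obtained countably many ergodic components, and Sataev \cite{Sa} finitely many, under conditions on the way orbits approach the singularities. The local ergodicity theorem of Liverani and Wojtkowski \cite{LW} covers symplectic maps whose singularities are aligned with the invariant cones. These results give no rates. Exponential mixing was proved by Young \cite{Yo} and Chernov \cite{Ch99}, and for multidimensional billiards by B\'alint and T\'oth \cite{BT}. Spectral gaps were found by Demers and Liverani \cite{DL} on surfaces, and by Baladi and Gou\"ezel in any dimension, first with a smooth invariant distribution \cite{BG1} and then under bunching \cite{BG2}. All these theorems on rates rest on a complexity bound and on some transversality. For piecewise affine maps, the bound is automatic if the branches share one linear part, which is the situation of \cite[\S 2.2]{BG1} (see also \cite{Ch92}). With several linear parts, the complexity can grow exponentially \cite{Bu97,KR}. To our knowledge, neither finiteness nor any rate of mixing was known in this generality, even for volume-preserving maps. It was also unknown whether complexity can really slow the mixing of such a map: slowly mixing conservative examples, such as \cite{LM}, are not uniformly hyperbolic.

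We answer both questions. Every conservative piecewise affine hyperbolic map has finitely many ergodic components and mixes faster than any power (Theorem~\ref{thm:main}). This is a hyperbolic counterpart of Tsujii's theorem. However, such a map need not mix exponentially (Theorem~\ref{thm:slow}). The complexity hypothesis in \cite{BG1,BG2} therefore cannot be removed from the general theory by finding better spaces of distributions. We also show that Theorem~\ref{thm:main} fails if ``affine'' is replaced by ``analytic'', or if volume is slightly contracted.

The main new idea is a way to avoid counting smoothness domains. Near a face of the singular set, the domains of an iterate are convex cones. However many there are, each is mapped into itself by a translation, and this translation can be shadowed by a zigzag of stable and unstable moves. Consequently, a set that is almost saturated by both stable and unstable manifolds cannot concentrate near the face. This Hardy-type inequality (Proposition~\ref{prop:hardy}) is proved by induction on the dimension of the face. It gives an isoperimetric inequality between the remote past and the remote future, which we turn into a rate by Cheeger's argument \cite{LS} and a weak Poincar\'e inequality in the spirit of \cite{RW}. The zigzag is a quantitative form of Hopf's argument. An induction over faces also appears in \cite{Ts01}, where it serves to bound a weighted complexity.

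In the counterexamples, complexity comes from a chaotic angular dynamics at a vertex, as in \cite{Bu97,KR}, and orbits are brought back repeatedly to the places where they are cut, as in \cite{Ts00,Bu01}. What is new is a conservative and hyperbolic mechanism for these returns. A contracted coordinate sets the scale at which an expanded coordinate is cut, and is then copied into an expanded coordinate.

Section~\ref{sec:statements} states the results, and Section~\ref{sec:examples} constructs the counterexamples. Section~\ref{sec:tools} collects elementary facts on stable and unstable moves. The key estimate is in Section~\ref{sec:hardy}, and Theorem~\ref{thm:main} is deduced from it in Section~\ref{sec:proof}. The appendix checks that the six-dimensional examples are mixing.

\section{Statements}\label{sec:statements}

Notations: Lebesgue measure is written $|\cdot|$ and is normalized so that the phase space has measure one. Relations between sets hold modulo null sets. A $C^r$ function on a subset of $\R^d$ is the restriction of a $C^r$ function on $\R^d$.

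\subsection{The setting}
Let $X\subset\R^d$ be the union of the closures of finitely many disjoint bounded open sets $O_1,\dots,O_I$. We consider maps $T:X\to X$ for which the sets $T(O_i)$ are disjoint.

\begin{definition}[Piecewise affine and piecewise analytic maps]
The map $T$ is \emph{piecewise affine} if each $O_i$ is a convex polytope on which $T$ agrees with an invertible affine map. It is \emph{piecewise analytic} if each $O_i$ is semianalytic and $T|_{O_i}$ extends to a real-analytic diffeomorphism on a neighborhood of $\overline{O_i}$. It is \emph{conservative} if $|\det DT|=1$.
\end{definition}

A conservative map is a measure-preserving bijection of $X$, modulo null sets. Maps of a torus are included, by cutting the torus open.

\begin{definition}[Hyperbolicity]\label{def:hyp}
The map $T$ is \emph{hyperbolic} if there are $C_0\ge1$, $\lambda\in(0,1)$ and, for almost every $x$, a $DT$-invariant splitting $\R^d=E^u(x)\oplus E^s(x)$ into subspaces of constant positive dimensions, such that for all $n\ge0$
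\[
|DT^n(x)v|\le C_0\lambda^n|v|\ \ (v\in E^s(x)),\qquad
|DT^n(x)v|\ge C_0^{-1}\lambda^{-n}|v|\ \ (v\in E^u(x)).
\]
\end{definition}

No continuity is required of the splitting. The boundaries of the $O_i$ may be in any position with respect to it.

\subsection{The main result}

\begin{thm}[Rapid mixing]\label{thm:main}
Let $T$ be a conservative piecewise affine hyperbolic map. Then its Pinsker $\sigma$-algebra is finite. Its atoms $X_1,\dots,X_L$ are permuted by $T$. Put
\[
\Pi f=\sum_{j=1}^L \frac{1_{X_j}}{|X_j|}\int_{X_j}f,\qquad
\Cor_n(f,g)=\int (f-\Pi f)\cdot g\circ T^n .
\]
For all $\beta\in(0,1]$ and $\gamma>0$, there is $C$ such that, for all $\beta$-H\"older functions $f,g$ and all $n\ge1$,
\[
|\Cor_n(f,g)|\le C\,n^{-\gamma}\,\|f\|_{C^\beta}\|g\|_{C^\beta}.
\]
\end{thm}

\subsection{Physical measures}
A probability measure is \emph{physical} if its basin has positive volume. The basin is the set of points $x$ for which $\frac1n\sum_{k<n}\delta_{T^kx}$ converges weakly to the measure.

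\begin{cor}\label{cor:phys}
A conservative piecewise affine hyperbolic map has finitely many physical measures. They are the ergodic components of Lebesgue measure, and their basins cover almost all of $X$. For each of them, H\"older observables satisfy the central limit theorem, possibly with zero variance.
\end{cor}

\subsection{Limits of the main result}

\begin{thm}[Failure of exponential mixing]\label{thm:slow}
There is a symplectic piecewise affine hyperbolic map of a convex polytope in $\R^4$ with the following property. For every integer $r\ge1$, there are $C^r$ functions $f,g$ and $C>0$ such that
\[
|\Cor_n(f,g)|\ge e^{-C\sqrt n}\quad\text{for infinitely many }n.
\]
In $\R^6$, there is such a map which is moreover mixing, so that $\Pi f=\int f$.
\end{thm}

\begin{cor}[No spectral gap]\label{cor:nogap}
Let $T$ be one of these maps, and let $r\ge1$. No Banach space $\mathcal B$ with continuous inclusions $C^r\subset\mathcal B\subset (C^r)'$ carries a bounded operator $\mathcal L$ of essential spectral radius $<1$ such that $\mathcal L^nf=f\circ T^{-n}$ for all $f\in C^r$ and $n\ge0$.
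\end{cor}
\begin{proof}
Otherwise $\Cor_n(f,g)$ would be, up to an exponentially small error, a finite sum of terms $P_j(n)z_j^n$ with $P_j$ polynomials and $|z_j|\ge1$. This sum tends to zero by Theorem~\ref{thm:main}, so it vanishes. This contradicts Theorem~\ref{thm:slow}.
\end{proof}

\begin{thm}[Analytic branches]\label{thm:analytic}
For all $r\ge1$ and $\epsilon>0$, there are a mixing symplectic piecewise analytic hyperbolic map in dimension six and $C^r$ functions $f,g$ such that
\[
\Bigl|\int f\cdot g\circ T^n-\int f\int g\Bigr|\ge n^{-1-\epsilon}\quad\text{for infinitely many }n.
\]
\end{thm}

\begin{thm}[Weak dissipation]\label{thm:diss}
For every $\epsilon>0$, there is a piecewise affine hyperbolic map in dimension four, with $1-\epsilon\le|\det DT|\le1$, which has infinitely many nonempty forward invariant open sets with pairwise disjoint closures. In particular, no finite family of physical measures has basins covering almost every point.
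\end{thm}

\begin{rmk}
We do not know the optimal general rate between those of Theorems~\ref{thm:main} and~\ref{thm:slow}. Nor do we know whether four is the smallest dimension in Theorem~\ref{thm:slow}.
\end{rmk}

\section{Examples}\label{sec:examples}

We use the theorem of Hadwiger and Glur \cite{HG}: two polygons of equal area can be cut into finitely many polygonal pieces which correspond under translations and point reflections. Applied to $\Lambda P$ and $P'$, it gives the following statement.
\begin{itemize}
\item[(HG)] If $P,P'$ are polygons and $\Lambda$ is a matrix such that $\Lambda P$ and $P'$ have the same area, there is a piecewise affine bijection $P\to P'$ with derivative $\pm\Lambda$ everywhere.
\end{itemize}

\subsection{Two particles in a wedge}\label{sub:constr}
Fix an integer $k\ge1$, and let
\[
V=\{(a,b): 0\le a\le1,\ 0\le b\le a^k\},\qquad V_n=V\cap\{2^{-n-1}<a<2^{-n}\}.
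\]
Put $V'=V\cap\{a<1/2\}$. For $0\le j<2^{k+1}$, the map
\[
F_j(a,b)=\bigl(2a,\ (b+ja^k)/2\bigr)
\]
preserves area and sends $V'$ onto $W_j=V\cap\{j<2^{k+1}b/a^k<j+1\}$. The sets $W_j$ tile $V$. Given $\Phi:V\to V$ and $\Psi:V_0\to V_0$, define $T$ on $X=V\times V$ by
\begin{equation}\label{eq:T}
T(p,q)=\begin{cases}(F_jp,\ F_j^{-1}q)&\text{if }p\in V',\ q\in W_j\quad\text{(a \emph{flight})},\\
(\Phi q,\ \Psi p)&\text{if }p\in V_0\quad\text{(a \emph{swap})}.\end{cases}
\end{equation}
Flights map $V_i\times V_j$ bijectively onto $V_{i-1}\times V_{j+1}$ for $i\ge1$. If $\Phi$ and $\Psi$ are bijections preserving $da\wedge db$, then $T$ is conservative and symplectic. The origin lies in the closure of $2^{(k+1)n}$ domains of $T^n$.

\smallskip
\emph{Choice of $\Psi$.} Let $h$ be an area-preserving bijection from $V_0$ to a rectangle $R$. For $k=1$, take it from (HG) with $\Lambda=\mathrm{Id}$. For $k\ge2$, take $h(a,b)=(a^{k+1}/(k+1),\,b/a^k)$. In both cases $Dh$ and $Dh^{-1}$ are bounded and preserve the vertical direction. Let $\Lambda_N(\alpha,\beta)=(-\beta/N,N\alpha)$, and let $\psi_N:R\to R$ be given by (HG) with $\Lambda=\Lambda_N$. We take $\Psi=\Psi_N:=h^{-1}\psi_Nh$, with $N$ large.

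\smallskip
\emph{Choice of $\Phi$.} For $k=1$, let $\Phi_0(a,b)=((a+3b)/2,\,2b)$. This map has determinant one and sends $V'$ into $V$. Put $\Phi=\Phi_0$ on $V'$. On $V_0$, let $\Phi$ be a bijection onto $V\setminus\Phi_0V'$ with derivative $\pm\Phi_0$, given by (HG).

For $k\ge2$, let $\Phi_0$ be the time-$t$ map, with $t>0$ small, of the Hamiltonian $b(a^k-b)(1-a)$. The Hamiltonian vanishes on $\partial V$, so $\Phi_0V=V$. Along the flow,
\begin{equation}\label{eq:adot}
\dot a=(a^k-2b)(1-a).
\end{equation}
Put $\Phi=\Phi_0$ on $V'$ and $\Phi=\Phi_0\Psi_1$ on $V_0$.

In both cases, $\Phi$ is a bijection of $V$ preserving $da\wedge db$, and it has the following properties.
\begin{itemize}
\item[(P1)] The image of the vertical direction under $D\Phi$ stays uniformly away from the vertical.
\item[(P2)] For $n\ge1$, the set $\Phi V_n$ is contained in $V_{n-1}\cup V_n\cup V_{n+1}$, and meets both $V_{n-1}$ and $V_n$ in positive area.
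\item[(P3)] If $k\ge2$ and $n\ge1$, the area of $V_n\setminus\Phi^{-1}V_n$ is at most $C4^{-kn}$.
\end{itemize}
For $k=1$, these follow from the formula for $\Phi_0$, which multiplies $a$ by a factor ranging over $[1/2,2]$. Let $k\ge2$. On $V'$, the first component of $D\Phi_0(0,1)$ is $-2t(1-a)+O(t^2)$. On $V_0$, the map $D\Psi_1$ already moves the vertical away from itself, and $D\Phi_0$ is close to the identity. This gives (P1). By \eqref{eq:adot}, $\Phi_0$ changes $a$ by at most $a^k/10$, and increases it on the side $b=0$. This gives (P2) and (P3).

The map $T$ is piecewise affine for $k=1$, and piecewise analytic for $k\ge2$.

\smallskip
\emph{The six-dimensional version.} Let $\tau$ be an ergodic translation of $R$, viewed as a torus. For $\omega\in\{0,1\}$, define $T_\omega$ by \eqref{eq:T} with $\Psi=h^{-1}\psi_N\tau^\omega h$. Let $B$ be the baker's map of the unit square, and let $\omega(y)\in\{0,1\}$ be its branch at $y$. Put
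\[
\hat T(x,y)=(T_{\omega(y)}x,\ By).
\]
This map is symplectic. We show in Appendix~\ref{app} that it is mixing.

\begin{lem}\label{lem:hyp}
If $N$ is large enough, $T$ and $\hat T$ are hyperbolic.
\end{lem}
\begin{proof}
The baker factor is hyperbolic, and the derivative of $\hat T$ is block diagonal. It therefore suffices to consider the two tangent planes of $V\times V$, which are either preserved or exchanged. Following one of them along an orbit, we see a sequence of $2\times2$ matrices repeating this pattern: some $DF_j$'s, one $D\Psi$, some $DF_j^{-1}$'s, one $D\Phi$.

In the first plane, use the cone $\CC^+=\{|\beta|\le\kappa|\alpha|\}$ and measure vectors by $|\alpha|$. In the second, use $\CC^-=\{|\beta|\ge\kappa'|\alpha|\}$ and measure vectors by $|\beta|$. We have
\[
DF_j(\alpha,\beta)=(2\alpha,\ \beta/2+c\alpha),\qquad DF_j^{-1}(\alpha,\beta)=(\alpha/2,\ 2\beta-c\alpha),
\]
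with $0\le c\le2k$. Suppose $\kappa,\kappa'\ge4k$. Then $DF_j$ maps $\CC^+$ uniformly inside itself, $DF_j^{-1}$ does the same for $\CC^-$, and both multiply sizes by at least $3/2$. By (P1), we can fix $\kappa'$ and then $\kappa$ so that $D\Phi$ maps $\CC^-$ uniformly inside $\CC^+$. It multiplies sizes by at least some $c_0>0$. For large $N$, the map $D\Psi$ sends $\CC^+$ uniformly inside $\CC^-$ and multiplies sizes by at least $4/c_0$. Thus vectors in the cones grow at a uniform exponential rate.

By compactness, along a two-sided sequence of these matrices there is an invariant family of lines lying in the cones, and another one avoiding their interiors. The angle between them is bounded below, by the uniform inclusions. The first family is exponentially expanded. As the determinants are at most one, the second is exponentially contracted.
\end{proof}

\subsection{Slow mixing}
Define the \emph{level} by $\lev=i+j$ on $V_i\times V_j$. It is constant during flights, and $|\{\lev=n\}|$ is a constant multiple of $(n+1)2^{-(k+1)n}$. Let $\chi:\R\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $p=(a,b)$ and $q=(a',b')$, put $\phi_n(p,q)=\chi(2^naa')$. Since $2^{\lev}aa'\in(1/4,1)$, we have
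\[
1_{\{\lev\ge n\}}\le\phi_n\le1_{\{\lev\ge n-2\}},\qquad \|\phi_n\|_{C^r}\le C_r2^{rn}.
\]
What follows applies equally to $T$ and $\hat T$.

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Take $k=1$. By (P2), a swap changes a positive level by at most one. An orbit that enters level $m$ lands in $V_m\times V_0$, so it keeps that level for at least $m+1$ iterates. To descend from level $2n$ or higher to level $n-1$, an orbit must enter each of the levels $2n-1,\dots,n$. Hence
\[
\lev(x)\ge2n\ \Longrightarrow\ \lev(T^tx)\ge n\quad\text{for }0\le t\le n^2.
\]
By Theorem~\ref{thm:main}, $\Pi$ is defined by a finite partition, so $\|\Pi\phi_n\|_\infty\to0$. For large $n$ and $t\le n^2$, we obtain
\[
\Cor_t(\phi_{2n+2},\phi_n)=\int\phi_{2n+2}\cdot(\phi_n-\Pi\phi_n)\circ T^t\ge\frac12\int\phi_{2n+2}\ge c\,2^{-4n}.
\]
Take $n=\lceil\sqrt t\,\rceil$. The norm of the bilinear form $\Cor_t$ on $C^r\times C^r$ is then at least $c_r2^{-(4+3r)\sqrt t}$. By the uniform boundedness principle, the sequence $2^{(5+3r)\sqrt t}\Cor_t(f,g)$ is unbounded for some pair $f,g\in C^r$.
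\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:analytic}]
Take $k\ge2$ and the mixing map $\hat T$. By (P3) and the invariance of volume, the points of level $n$ that change level within $t$ steps have measure at most $Ct4^{-kn}$. For $t\le c2^{(k-1)n}$, this is at most half of $|\{\lev=n\}|$. For such $t$ and large $n$,
\[
\int\phi_n\cdot\phi_n\circ \hat T^t-\Bigl(\int\phi_n\Bigr)^2\ge\tfrac12|\{\lev=n\}|-C|\{\lev=n\}|^2\ge c\,2^{-(k+1)n}.
\]
The correlation form at time $t$ thus has norm at least $c\,t^{-(k+1+2r)/(k-1)}$ on $C^r\times C^r$. Choose $k$ with $(k+1+2r)/(k-1)<1+\epsilon$, and use the uniform boundedness principle again.
\end{proof}

\subsection{Weak dissipation}

\begin{proof}[Proof of Theorem~\ref{thm:diss}]
Take $k=1$ and a small $\eta>0$. Let
\[
J=(\tfrac12+\eta,\ 1-\eta),\qquad J'=\bigl((1-\eta)(\tfrac12+\eta),\ 1-\eta\bigr).
\]
The closures of both intervals lie in $(1/2,1)$. In \eqref{eq:T}, take $\Phi(a,b)=((1-\eta)a+\eta b,\,b)$. This map sends $V$ injectively into itself, satisfies (P1), and multiplies $a$ by a factor in $[1-\eta,1]$. By (HG), choose a bijection $\Psi:V_0\to V\cap\{a\in J\}$ with derivative $\pm\nu\Lambda_N$, where $\nu^2$ is the ratio of the areas.

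The Jacobian of $T$ is $1$ or $(1-\eta)\nu^2$, and the latter tends to $1$ with $\eta$. The proof of Lemma~\ref{lem:hyp} applies for large $N$, once orbits with a finite past are formally completed by flights. The open sets
\[
U_n=\operatorname{int}X\cap\bigcup_{i+j=n}\{2^ia\in J',\ 2^ja'\in J\}
\]
are preserved by flights and by swaps, and their closures are disjoint. A measure whose basin meets $U_n$ in positive volume is supported in $\overline{U_n}$, which gives the last assertion.
\end{proof}

\section{Tools: stable and unstable moves}\label{sec:tools}

From now on, $T$ is a conservative piecewise affine hyperbolic map. We write $\Cs$ for constants depending only on $T$.

\subsection{Cells}
Let $S$ be a finite union of hyperplanes containing every $\partial O_i$. Subdividing, we may assume that each $O_i$ is a connected component of $\R^d\setminus S$. We discard an invariant null set, so that the remaining orbits avoid $S$ and carry the hyperbolic splitting.

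Let $\PP=\{O_i\}$ and $\PP_a^b=\bigvee_{k=a}^bT^{-k}\PP$. Let $\FF_a^b$ be the corresponding $\sigma$-algebra, infinite $a$ or $b$ being allowed. For finite $a\le0\le b$, the elements of $\PP_a^b$, called \emph{cells}, are open convex polytopes. On each of them, the maps $T^k$ with $a\le k\le b$ are affine. Let $\pi^u_x,\pi^s_x$ be the projections associated with the splitting at $x$.

\begin{lem}\label{lem:lin}
The projections $\pi_x^u,\pi_x^s$ are uniformly bounded, and the cells of $\PP_{-m}^m$ have diameter at most $\Cs\lambda^m$. Moreover, there is $m_0$ with the following property. Let $m\ge m_0$, let $x'$ lie in the cell of $\PP_{-m}^0$ containing $x$, and let $x''$ lie in the cell of $\PP_0^m$ containing $x$. Then $E^u(x')\oplus E^s(x'')=\R^d$, and the associated projections are within $\Cs\lambda^m$ of $\pi^u_x,\pi^s_x$.
\end{lem}
\begin{proof}
Fix $n$ with $C_0\lambda^n\le1/2$. Then
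\[
|DT^n(x)v|\ge2|\pi^u_xv|-\tfrac12(|\pi_x^uv|+|v|),
\]
which bounds the projections. It follows that
\[
|\pi^u_xv|\le\Cs\lambda^m(|DT^m(x)v|+|v|),\qquad |\pi^s_xv|\le\Cs\lambda^m(|DT^{-m}(x)v|+|v|).
\]
Applied to the difference of two points in a cell, these inequalities bound the diameter. Applied to $v\in E^s(x'')$ and to $v\in E^u(x')$, they show that these spaces are $\Cs\lambda^m$-close to $E^s(x)$ and $E^u(x)$.
\end{proof}

In particular $\PP$ is generating. By the theorem of Rokhlin and Sinai \cite{RS}, the past and future tail $\sigma$-algebras of a finite partition coincide. For a generating partition they equal the Pinsker $\sigma$-algebra, which we denote by
\[
\TT=\bigcap_m\FF_m^\infty=\bigcap_m\FF_{-\infty}^{-m}.
\]

\subsection{Moves}
For $K\ge0$, put
\[
\rho_K(x)=\inf_{|k|\ge K}\lambda^{-|k|/2}d(T^kx,S),\qquad\rho=\rho_0 .
\]
Since volume is invariant, summing over $k$ gives
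\begin{equation}\label{eq:rho}
|\{\rho\le r\}|\le\Cs r .
\end{equation}

We work with a finite time horizon $N\ge m_0$, on which no constant will depend. The cells of $\PP_{-N}^0$ are called \emph{past cells}, and those of $\PP_0^N$ \emph{future cells}. Choose a point in each past cell, and let $\tilde E^u(x)$ be the unstable space at the point chosen in the past cell of $x$. Define $\tilde E^s(x)$ in the same way from the future cells.

\begin{lem}\label{lem:move}
Let $C_0|v|<\rho(x)$. If $v\in\tilde E^u(x)$, then $x+v$ lies in the past cell of $x$. If $v\in\tilde E^s(x)$, it lies in the future cell of $x$.
\end{lem}
\begin{proof}
In the second case, $|DT^k(x)v|\le C_0\lambda^k|v|<d(T^kx,S)$ for $0\le k\le N$. So $T^kx+DT^k(x)v$ lies in the same $O_i$ as $T^kx$, and these points form the orbit of $x+v$. The first case is symmetric.
\end{proof}

\begin{lem}[Translations]\label{lem:trans}
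Let $A$ be a union of future cells and $B$ a union of past cells. For every $e\in\R^d$,
\[
|A\cap B\cap\{\rho>\Cs|e|\}|\le|B\cap(A-e)|.
\]
\end{lem}
\begin{proof}
For $z$ in the set on the left, write $e=e^u+e^s$ along $\tilde E^u(z)\oplus\tilde E^s(z)$, and put $x=z-e^u$. By Lemmas~\ref{lem:lin} and~\ref{lem:move}, $x$ lies in the past cell of $z$, and $x+e=z+e^s$ lies in its future cell. Thus $x\in B\cap(A-e)$. These two cells determine $e^u$, so $x$ determines $z$. The map $z\mapsto x$ is therefore an injective piecewise translation, and preserves measure.
\end{proof}

\begin{lem}[Approximate Markov property]\label{lem:markov}
For every bounded $\FF_{-m}^\infty$-measurable function $f$,
\[
\|\E(f|\FF_{-\infty}^m)-\E(f|\FF_{-m}^m)\|_1\le\Cs\lambda^m\|f\|_\infty .
\]
\end{lem}
\begin{proof}
We may assume that $m$ is large. Write $\E_m=\E(\cdot|\FF_{-m}^m)$. By duality and approximation, it is enough to prove
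\begin{equation}\label{eq:markov}
\int\E_mg\cdot\E_mf\le\int gf+\Cs\lambda^m
\end{equation}
when $0\le f,g\le1$, $f$ is $\FF_{-m}^N$-measurable and $g$ is $\FF_{-N}^m$-measurable, with $N\ge m$. Indeed, the opposite estimate follows by replacing $f$ with $1-f$.

Let $Z\in\PP_{-m}^m$, and let $Z_*=Z\cap\{\rho>\Cs\lambda^m\}$ with a large constant. For $x,y\in Z_*$, let $[x,y]$ be the intersection point of $x+\tilde E^u(x)$ and $y+\tilde E^s(y)$. By Lemmas~\ref{lem:lin} and~\ref{lem:move}, it lies in the past cell of $x$ and in the future cell of $y$. So it belongs to $Z$, and $g(x)f(y)=(gf)([x,y])$.

The map $(x,y)\mapsto([x,y],[y,x])$ is affine on each product of two cells of $\PP_{-N}^N$. Its linear part is within $\Cs\lambda^m$ of the involution
\[
(x,y)\mapsto(\pi_z^sx+\pi_z^uy,\ \pi_z^ux+\pi_z^sy),
\]
where $z$ is any point of $Z$. Its Jacobian is therefore $1+O(\lambda^m)$. It is injective on $Z_*\times Z_*$, since the cells of the two image points determine those of $x$ and $y$. Hence
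\[
\int_{Z_*}g\ \int_{Z_*}f\le(1+\Cs\lambda^m)\,|Z|\int_Zgf .
\]
Divide by $|Z|$ and sum over $Z$. Since $\sum|Z\setminus Z_*|\le\Cs\lambda^m$ by \eqref{eq:rho}, this gives \eqref{eq:markov}.
\end{proof}

\section{Towards an isoperimetric inequality}\label{sec:hardy}

Fix $s\in(0,1/2]$. We write $C_s$ for constants depending only on $T$ and $s$.

\subsection{A Hardy inequality}
In this subsection, $A$ is a union of future cells, $B$ is a union of past cells, and $\epsilon=|A\sd B|$. The horizon $N$ can be increased at will. We assume that, for some $M\ge0$,
\begin{equation}\label{eq:H}
|\{x\in A: d(T^kx,S)<r\}|\le M\lambda^{-s|k|/4}r^s\qquad(k\in\Z,\ r>0).
\end{equation}
Summing over $|k|\ge K$ gives
\begin{equation}\label{eq:HK}
|A\cap\{\rho_K<r\}|\le C_sM\lambda^{sK/4}r^s .
\end{equation}
For a proper affine subspace $\Sigma$ of $\R^d$, put
\[
\QQ(\Sigma)=\sup_{r>0}\ r^{-s}\,|\{x\in A: d(x,\Sigma)<r\}|.
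\]
This is finite, because the measure on the right is at most $\Cs r$.

\begin{prop}\label{prop:hardy}
For every proper affine subspace $\Sigma$ and every $\eta>0$, there is a constant $C$, depending only on $T,s,\Sigma,\eta$, such that
\[
\QQ(\Sigma)\le\eta M+C\,(|A|+\epsilon^{1-s}).
\]
\end{prop}

\begin{proof}
We argue by induction on $\dim\Sigma$. The proof uses a small number $\theta$, the integer $\nu=\lceil\Cs/\theta\rceil$, an integer $K\ge m_0$ which is large in terms of $\theta$, and a number $D$ which is large in terms of $K$. They are fixed in this order, independently of $A$ and $B$. We take $N\ge K$. Fix $r>0$, and let $A_r=\{x\in A:d(x,\Sigma)<r\}$.

\smallskip
\emph{First step: removing bad points.} Let $Z\in\PP_{-K}^K$. For $|k|\le K$ and a hyperplane $H$ of $S$, the function $y\mapsto d(T^ky,H)$ on $Z$ is the restriction of a nonconstant affine function $\ell$ on $\R^d$. We call it a \emph{form of $Z$ at time $k$}. The cell $Z$ is the set where all its forms are positive. For $z\in Z$, we have $|d\ell(v)|\le|DT^k(z)v|$. There are finitely many forms altogether.

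Let $G$ be the set of $x\in A_r$ such that $\rho(x)\ge\theta r$, and such that $d(x,\{\ell=0\})\ge Dr$ for every form $\ell$ which does not vanish identically on $\Sigma$.

Let $\Sigma_1,\dots,\Sigma_P$ be the nonempty sets among the intersections $\Sigma\cap\{\ell=0\}$, for these forms $\ell$. Their dimension is smaller than that of $\Sigma$, and there are none if $\Sigma$ is a point. Two disjoint affine subspaces are at positive distance. For two intersecting ones, the distance to the intersection is bounded by a multiple of the sum of the distances to each. Hence there are $r_0>0$ and $D'$, depending only on $\Sigma,K,D$, such that for $r\le r_0$ a point of $A_r$ failing the second condition is within $D'r$ of some $\Sigma_j$. With \eqref{eq:HK}, this gives
\begin{equation}\label{eq:step1}
|A_r\setminus G|\le C_sM(\theta r)^s+(D'r)^s\sum_{j=1}^P\QQ(\Sigma_j)\qquad(r\le r_0).
\end{equation}

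\smallskip
\emph{Second step: a zigzag inside each cell.} Fix $Z\in\PP_{-K}^K$ and a point $z\in Z\setminus\Sigma$. Let $e$ be the unit vector pointing from the orthogonal projection of $z$ on $\Sigma$ towards $z$. Then $e$ is orthogonal to $\Sigma$, and
\begin{equation}\label{eq:pos}
d\ell(e)>0\quad\text{for every form $\ell$ of $Z$ vanishing on $\Sigma$}.
\end{equation}
Put $e^u=\pi^u_ze$ and $e^s=\pi^s_ze$. For $y\in Z$, let $\xi^u(y)$ be the projection of $e$ on $\tilde E^u(y)$ along $E^s(z)$. Let $\xi^s(y)$ be the projection of $e$ on $\tilde E^s(y)$ along $E^u(z)$. These vectors are bounded, by Lemma~\ref{lem:lin}. Moreover,
\begin{equation}\label{eq:err}
|DT^k(z)(\xi^u(y)-e^u)|+|DT^k(z)(\xi^s(y)-e^s)|\le\Cs\lambda^K\qquad(|k|\le K).
\end{equation}
Indeed, $DT^{-K}(z)$ sends both $\xi^u(y)$ and $e^u$ to vectors of size at most $\Cs\lambda^K$. Their difference lies in $E^s(z)$, so it stays this small at all later times. The second term is handled symmetrically.

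Let $h=r/\nu$. For $x\in G\cap Z$, define $y_0=x$ and, for $0\le i<280\nu$,
\[
y_{i+1}=y_i+h\,\xi^u(y_i)\ \ \text{($i$ even)},\qquad y_{i+1}=y_i+h\,\xi^s(y_i)\ \ \text{($i$ odd)}.
\]
We claim that all these points lie in $Z$, and that
\begin{equation}\label{eq:near}
d(T^ky_i,S)\ge\tfrac12\theta r\lambda^{|k|/2}\qquad(|k|\le K).
\end{equation}
Suppose this holds for the indices smaller than $i$. By \eqref{eq:err},
\begin{equation}\label{eq:yi}
y_i=x+\lfloor i/2\rfloor he+1_{\{i\text{ odd}\}}\,he^u+w_i,
\end{equation}
where $|DT^k(z)w_i|\le\Cs r\lambda^K$ for $|k|\le K$. Let $\ell$ be a form of $Z$ at time $k$.

Assume first that $\ell$ vanishes on $\Sigma$. Then $d\ell(e^u)\ge-\Cs\lambda^{|k|}$. For $k\le0$, this holds because $e^u$ is contracted in the past. For $k\ge0$, it follows from \eqref{eq:pos}, since $e^u=e-e^s$ and $e^s$ is contracted in the future. Using \eqref{eq:pos} once more, we get
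\[
\ell(y_i)\ge\theta r\lambda^{|k|/2}-\Cs h\lambda^{|k|}-\Cs r\lambda^K\ge\tfrac12\theta r\lambda^{|k|/2},
\]
by the choice of $\nu$ and $K$.

If $\ell$ does not vanish on $\Sigma$, we use $|y_i-x|\le\Cs r$. This gives $\ell(y_i)\ge|d\ell|(D-\Cs)r\ge r$, by the choice of $D$. The claim follows.

\smallskip
\emph{Third step: most zigzags stay in $A$.} Do the above in every cell $Z$, so that $y_i$ becomes a piecewise translation defined almost everywhere on $G$. Put
\[
Y=(A\sd B)\cup\bigl(A\cap\{\rho_K<\theta r/2\}\bigr),\qquad |Y|\le\epsilon+C_sM\lambda^{sK/4}r^s .
\]
Let $G_i$ be the set of $x\in G$ for which $y_0,\dots,y_{i-1}\notin Y$. We show by induction that $x\mapsto y_i$ is injective on $G_i$, with values in $A\cup B$.

This is clear for $i=0$. Let $x\in G_{i+1}$. Since $y_i\in(A\cup B)\setminus Y$, we have $y_i\in A\cap B$. Together with \eqref{eq:near}, we also get $\rho(y_i)\ge\theta r/2$. By the choice of $\nu$, Lemma~\ref{lem:move} applies to the next move. If $i$ is even, then $y_{i+1}$ lies in the past cell of $y_i$, hence in $B$. The two points also lie in the same cell $Z$, so $\xi^u(y_{i+1})=\xi^u(y_i)$. Thus $y_{i+1}$ determines $y_i$. If $i$ is odd, the same argument with future cells gives $y_{i+1}\in A$. This completes the induction.

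An injective piecewise translation preserves measure, so $|G_i\setminus G_{i+1}|\le|Y|$. The set $G_*=G_{280\nu+1}$ therefore satisfies
\begin{equation}\label{eq:step3}
|G\setminus G_*|\le281\nu\,\bigl(\epsilon+C_sM\lambda^{sK/4}r^s\bigr).
\end{equation}

\smallskip
\emph{Fourth step: comparing two scales.} For $j=1,\dots,28$, the map $y_{10j\nu}$ sends $G_*$ to a subset of $A$ of the same measure. By \eqref{eq:yi}, since $K$ is large, the points of this subset satisfy $|d(\cdot,\Sigma)-5jr|\le2r$. These $28$ subsets are disjoint, and they lie within $196r$ of $\Sigma$. As $s\le1/2$, we obtain
\[
28\,|G_*|\le(196r)^s\QQ(\Sigma)\le14\,r^s\QQ(\Sigma).
\]
Add this to \eqref{eq:step1} and \eqref{eq:step3}. For $\epsilon\le r\le r_0$, we find
\[
r^{-s}|A_r|\le\tfrac12\QQ(\Sigma)+C_sM\bigl(\theta^s+\nu\lambda^{sK/4}\bigr)+D'^{\,s}\sum_{j=1}^P\QQ(\Sigma_j)+281\nu\,\epsilon^{1-s}.
\]
For $r<\epsilon$, we have $r^{-s}|A_r|\le\Cs\epsilon^{1-s}$. For $r>r_0$, we have $r^{-s}|A_r|\le r_0^{-s}|A|$.

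Choose $\theta$, and then $K$, so that $C_s(\theta^s+\nu\lambda^{sK/4})\le\eta/4$. This fixes $D'$ and the $\Sigma_j$. Apply the induction hypothesis to each $\Sigma_j$, with $\eta/(4PD'^{\,s})$ in place of $\eta$. Taking the supremum over $r$ gives
\[
\QQ(\Sigma)\le\tfrac12\QQ(\Sigma)+\tfrac12\eta M+C(|A|+\epsilon^{1-s}),
\]
and the proposition follows.
\end{proof}

\subsection{Small sets}

\begin{prop}\label{prop:small}
There is $\delta_s>0$ with the following property. If $m\ge0$, $A\in\FF_m^\infty$ and $B\in\FF_{-\infty}^{-m}$ satisfy $\Cs\lambda^{m/4}<|A|<\delta_s$, then
\[
|A|\le C_s|A\sd B|^{1-s}.
\]
\end{prop}
\begin{proof}
By approximation, we may assume that $A$ and $B$ depend on finitely many symbols. Put $\epsilon=|A\sd B|$.

We first move to a time at which $A$ is closest to the singularities. For $t\in\Z$, let
\[
M_t=\sup_{r>0}r^{-s}|\{x\in A:d(T^tx,S)<r\}|.
\]
The measure on the right is at most $\min(|A|,\Cs r)$, and equals $|A|$ when $r$ exceeds the diameter of $X$. Hence
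\[
\Cs^{-s}|A|\le M_t\le\Cs^s|A|^{1-s}.
\]
Let $t$ maximize $\lambda^{s|t|/4}M_t$. Comparing with time $0$ gives $\lambda^{|t|/4}\ge|A|/\Cs$. Thus $|t|<m$, by the lower bound on $|A|$.

Replace $A$ and $B$ by $T^tA$ and $T^tB$. They are now unions of future cells and of past cells, for a large horizon. By maximality, \eqref{eq:H} holds with $M=M_t$. Moreover $M\le\sum_H\QQ(H)$, where $H$ ranges over the hyperplanes of $S$. Proposition~\ref{prop:hardy}, with $\eta$ small, yields $M\le M/2+C_s(|A|+\epsilon^{1-s})$. So
\[
M\le C_s(|A|+\epsilon^{1-s}).
\]

Now average Lemma~\ref{lem:trans} over $|e|<r$. This gives
\[
|A\cap B\cap\{\rho>\Cs r\}|\le\Cs r^{-d}|A||B|.
\]
Combining it with \eqref{eq:HK} for $K=0$, we get
\[
|A|\le\epsilon+C_sr^s(|A|+\epsilon^{1-s})+\Cs r^{-d}|A|(|A|+\epsilon).
\]
Fix $r$ with $C_sr^s\le1/4$, and then $\delta_s$ with $\Cs r^{-d}\delta_s\le1/4$. Since $\epsilon\le\epsilon^{1-s}$, the result follows.
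\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\emph{First step: finiteness.} Let $A\in\TT$ have positive measure. Proposition~\ref{prop:small}, with $B=A$ and $m$ large, shows that $|A|\ge\delta_{1/2}$. So $\TT$ is finite. Its atoms are permuted by $T$, and $\Pi=\E(\cdot|\TT)$ commutes with composition by $T$.

\smallskip
\emph{Second step: an isoperimetric inequality.} We claim that, for $A\in\FF_m^\infty$ and $B\in\FF_{-\infty}^{-m}$,
\begin{equation}\label{eq:iso}
\min_{E\in\TT}|A\sd E|\le C_s\lambda^{-sm/2}|A\sd B|+C_s\lambda^{m/4}.
\end{equation}
Put $\epsilon=|A\sd B|$, and let $E$ realize the minimum. If $|A\sd E|<\delta_s$, apply Proposition~\ref{prop:small} to $A\sd E$ and $B\sd E$. It gives $|A\sd E|\le C_s\epsilon^{1-s}+\Cs\lambda^{m/4}$. Distinguishing whether $\epsilon\ge\lambda^{m/2}$ or not, we see that $\epsilon^{1-s}\le\lambda^{-sm/2}\epsilon+\lambda^{m/4}$. This proves \eqref{eq:iso} in this case.

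If \eqref{eq:iso} failed for every constant in the remaining case, there would be $m_j\to\infty$ and sets $A_j\in\FF_{m_j}^\infty$, $B_j\in\FF_{-\infty}^{-m_j}$, with $|A_j\sd B_j|\to0$ and $A_j$ at distance at least $\delta_s$ from $\TT$. For each fixed $k$, Lemma~\ref{lem:markov} gives
\[
\|1_{A_j}-\E(1_{A_j}|\FF_{-k}^k)\|_1\le2|A_j\sd B_j|+\Cs\lambda^k .
\]
Since $\FF_{-k}^k$ is finite, the sequence $1_{A_j}$ is relatively compact in $L^1$. Its limit points are indicators of sets in $\bigcap_m\FF_m^\infty=\TT$. This is a contradiction.

\smallskip
\emph{Third step: a weak Poincar\'e inequality.} Let $u$ be $\FF_m^\infty$-measurable and $v$ be $\FF_{-\infty}^{-m}$-measurable, both with values in $[-1,1]$. We claim that
\begin{equation}\label{eq:poinc}
\|u-\Pi u\|_2^2\le C_s\lambda^{-sm}\|u-v\|_2^2+C_s\lambda^{m/4}.
\end{equation}
Let $c$ be the function equal, on each atom of $\TT$, to a median of $u$ on that atom. Put $u_+=\max(u-c,0)$ and $v_+=\max(v-c,0)$. For $t\ge0$, the set $\{u_+^2>t\}$ fills at most half of each atom, so its distance to $\TT$ is its measure. Apply \eqref{eq:iso} to $\{u_+^2>t\}$ and $\{v_+^2>t\}$, and integrate over $t\in[0,4]$. With $\Gamma=C_s\lambda^{-sm/2}$, this gives
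\begin{align*}
\|u_+\|_2^2&\le\Gamma\|u_+^2-v_+^2\|_1+C_s\lambda^{m/4}\\
&\le\Gamma\|u-v\|_2\bigl(2\|u_+\|_2+\|u-v\|_2\bigr)+C_s\lambda^{m/4}.
\end{align*}
Hence $\|u_+\|_2^2$ is bounded by the right side of \eqref{eq:poinc}. The same holds for the negative part of $u-c$. Since $\|u-\Pi u\|_2\le\|u-c\|_2$, the claim follows.

\smallskip
\emph{Fourth step: the rate.} Let $f$ be $\FF_0^\infty$-measurable, with values in $[-1,1]$ and $\Pi f=0$. Put $f_n=\E(f|\FF_{-\infty}^{-n})$ and $a_n=\|f_n\|_2^2$. Then $a_n$ is nonincreasing, $\Pi f_n=0$, and
\[
\|f_n-f_{n+4m}\|_2^2=a_n-a_{n+4m}.
\]
By Lemma~\ref{lem:markov}, shifted in time, the function $u=\E(f|\FF_{-n-2m}^{-n})$ satisfies $\|u-f_n\|_2^2\le\Cs\lambda^m$. Apply \eqref{eq:poinc} to $u\circ T^{n+3m}$ and $f_{n+4m}\circ T^{n+3m}$. We obtain
\[
a_n\le\Gamma_m(a_n-a_{n+4m})+C_s\lambda^{m/4},\qquad\Gamma_m=C_s\lambda^{-sm}\ge1 .
\]
Iterating this gives
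\[
a_{4mj}\le(1-1/\Gamma_m)^j+C_s\lambda^{m/4}.
\]
Take $j=\lceil m\Gamma_m\log(1/\lambda)\rceil$. We see that $a_n\le C_s\lambda^{m/4}$ whenever $n\ge C_s\lambda^{-2sm}$. As $m$ is arbitrary,
\begin{equation}\label{eq:rate}
\|\E(f|\FF_{-\infty}^{-n})\|_2\le C_s\,n^{-1/(16s)}.
\end{equation}

Finally, let $f,g$ be $\beta$-H\"older, and let $k=\lfloor n/3\rfloor$. By Lemma~\ref{lem:lin}, replacing $f,g$ by their conditional expectations $f',g'$ with respect to $\FF_{-k}^k$ changes $\Cor_n$ by at most $\Cs\lambda^{\beta k}\|f\|_{C^\beta}\|g\|_{C^\beta}$. Moreover,
\[
\Cor_n(f',g')=\int f'\circ T^{k-n}\cdot(g'-\Pi g')\circ T^k .
\]
The first factor is $\FF_{-\infty}^{2k-n}$-measurable. The second is $\FF_0^\infty$-measurable and is annihilated by $\Pi$. By \eqref{eq:rate}, the integral is at most $C_sn^{-1/(16s)}\|f\|_\infty\|g\|_\infty$. Since $s$ is arbitrarily small, the theorem is proved.
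\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:phys}]
Invariant sets belong to $\TT$, so the ergodic components are the unions of the cycles of atoms. By Birkhoff's theorem their basins cover almost every point, and there is no other physical measure.

Let $f$ be H\"older, and put $\varphi=f-\Pi f$. By \eqref{eq:rate} and the approximation used above,
\[
\sum_{n\ge1}\|\E(\varphi|\FF_{-\infty}^{-n})\|_2+\sum_{n\ge1}\|\varphi-\E(\varphi|\FF_{-\infty}^n)\|_2<\infty .
\]
By Gordin's theorem \cite{Go}, this condition implies the central limit theorem for $\varphi$ on each ergodic component. On such a component, $\Pi f$ is periodic under $T$, so its centered Birkhoff sums are bounded.
\end{proof}

\appendix
\section{Mixing of the six-dimensional examples}\label{app}

We use the notation of \S\ref{sub:constr}. The first part of the argument is the usual one for independent random compositions.

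\begin{prop}
For every $k\ge1$, the map $\hat T$ is mixing.
\end{prop}
\begin{proof}
Let $\omega_n=\omega(B^ny)$. Take any finite partition of $V\times V$, and join it with the partition defined by $\omega_0$. Let $\TT'$ be the tail $\sigma$-algebra of the result, which is $\hat T$-invariant. It suffices to show that $\TT'$ is trivial, since the factors generated by such partitions approximate every measurable set.

Let $A\in\TT'$. As the past and future tails coincide, $1_A$ is a function of $(x,(\omega_n)_{n\ge0})$, and also a function of $(x,(\omega_n)_{n<0})$. By independence, it depends on $x$ only. We therefore view elements of $\TT'$ as subsets of $V\times V$, and then $\hat TA=T_0A=T_1A$.

On $V_0\times V$, we have $T_0^{-1}T_1(p,q)=(h^{-1}\tau h\,p,\ q)$, and $\tau$ is ergodic. So $1_A$ does not depend on $p$ on $V_0\times V$. Applying this to $\hat T^{-1}A$ and taking the image under the swap, we see that $1_A$ does not depend on $q$ on $V\times V_0$.

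Now $n$ flights map $V_n\times V_0$ onto $V_0\times V_n$, and the second component of the image depends only on $q$. Hence, on $V_n\times V_0$, the function $1_A=1_{\hat T^nA}\circ T_0^n$ depends only on $q$, and also only on $p$. It is therefore a constant $c_n(A)$.

One more iterate maps $V_0\times V_n$ onto $\Phi V_n\times V_0$. By (P2), for $n\ge1$,
\[
c_n(A)=c_n(\hat T^{n+1}A)=c_{n-1}(\hat T^{n+1}A).
\]
As $A$ ranges over $\TT'$, so does $\hat T^{n+1}A$. Thus $c_n=c_{n-1}$, and we call the common value $c(A)$. The same identity shows that $c(\hat T^2A)=c(\hat T^3A)=c(A)$, and hence $c(\hat TA)=c(A)$. Almost every point is the image of a point of $V\times V_0$ under finitely many flights. It follows that $1_A=c(A)$ almost everywhere.
\end{proof}

\end{document}
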